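# Modular Ortholattices, Soft Extensions, and Hilbert's Tenth Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a criterion for an identity to hold in all modular ortholattices, that is, to be a law of the quantum logic of Birkhoff and von Neumann. Terms are read as protocols, and their non-zero values as finite processes subject to linear constraints on inner products. A softness theorem for the free skew field shows that every consistent set of constraints is realized in finite dimension. It follows that the variety of modular ortholattices is generated by its members of finite height, and that of ∗-regular rings by its simple Artinian members. We also prove that the word problem for free modular ortholattices is many-one equivalent to Hilbert's tenth problem over the rationals. Given the negative solution of the latter announced in 2026, this word problem is unsolvable.

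# 0. Introduction

Birkhoff and von Neumann [BvN36] proposed that the propositions about a quantum system form a modular ortholattice. The first examples were lattices of subspaces of finite-dimensional inner product spaces, and continuous geometries supplied examples without atoms. Two questions arise at once. Does every law of the finite-dimensional examples hold in general, or more precisely, is the variety generated by its members of finite height? And can one decide which identities are laws? To our knowledge both have remained open; see [HR00, Her10] and the surveys [BH00, HW21] for background.

The neighbouring word problems have long been settled. Those for free lattices [Whi41] and free ortholattices [Bru76] are solvable, while that for free modular lattices is not [Fre80]. For modular ortholattices the known results concern presentations or proper subclasses. Roddy [Rod89] found a finite presentation with unsolvable word problem, and Herrmann, Micol and Roddy [HMR05] obtained undecidability of the identities of the $n$-distributive ones for large $n$. Herrmann and Roddy [HR00] studied the subvariety generated by the members of finite height. Herrmann [Her10] showed that it contains the projection lattices of finite von Neumann factors, whose identities are decidable.

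Our method has parallels in another line of work. Whitman solved the word problem for lattices by showing that an inequality in a free lattice always has a reason among smaller terms. Joyal [Joy95] carried this property, called softness, to categories, and Cockett and Seely [CS01] gave its proof theory for finite sums and products. Pastro [Pas04] extended it to many channels. In his thesis a formula is a protocol and a proof is a process. A consistent set of local facts about a process is closed up under a few rules, and softness identifies the resulting model with the free one.

We use similar language for modular ortholattices and obtain three theorems.

**Theorem A.** *An identity that holds in all modular ortholattices of finite height holds in all modular ortholattices.*

**Theorem B.** *The variety of ∗-regular rings, with the Moore–Penrose inverse as an operation, is generated by its simple Artinian members.*

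**Theorem C.** *The set of identities of modular ortholattices is many-one equivalent to the set of integer polynomials that have a rational zero.*

A recent preprint of OpenAI [Ope26] proves that no algorithm decides whether an integer polynomial has a rational zero. With that result, Theorem C shows that **the word problem for the free modular ortholattice on countably many generators is unsolvable**. We have not checked that preprint, and Pasten and Vidaux [PV26] describe it as still awaiting verification. Theorems A, B and C do not use it. By Theorem C, any proof of unsolvability must also prove its main result.

An example shows how arithmetic enters. Suppose that a vector $v$ lies in
$$((x\wedge y)\vee x')\wedge((x\wedge y')\vee x').$$
At a meet the vector is passed to both sides, and at a join it is split. Thus $v=a+b=c+d$ with $a\in x\wedge y$, $c\in x\wedge y'$ and $b,d\in x'$. The vector $a-c=d-b$ is orthogonal to itself, so $a=c$. Then $a$ is orthogonal to itself as well, so $v\in x'$.

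The term does not name the vector $a-c$. It had to be found, and finding such combinations in general means solving quadratic equations over $\mathbb Q$. Our softness theorem says that, when no such combination is left, there is no further obstruction to a finite-dimensional model.

**Outline of this paper.** Section 1 fixes notation and states the classical results we use. Section 2 introduces processes and reduces the problem to rings and to lattices of height at most three. Section 3 proves the softness theorem. Section 4 derives a Whitman theorem, and with it Theorems A and B. Section 5 proves Theorem C. The appendix treats height three.

**Contributions of this paper.** The softness theorem and Theorems A, B and C are, as far as we know, new. We take the language of protocols and processes from [Pas04], but no theorem of that thesis is needed. Several ingredients are older. Restricting a term to finitely many vectors is standard in atomic lattices [HR00, Her18], and the passage to simple lattices appears in [HR00]. Forcing relations by terms goes back to Huhn and Freese (see [Fre80, Her18]). The homogenization in Section 5.2 is a device of R. M. Robinson (see [Mat93]).

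# 1. Algebraic Preliminaries

This section collects the notions we need and the facts that will be quoted without proof.

## 1.1 Modular ortholattices

A **modular ortholattice** (MOL) is a bounded modular lattice with an order-reversing involution $a\mapsto a'$ such that $a\wedge a'=0$. We write $a\perp b$ for $a\le b'$, and put $\varphi_p(a)=p\wedge(p'\vee a)$. The **height** is the supremum of the lengths of chains.

Each **section** $[0,u]$ is a MOL under $a\mapsto a'\wedge u$, with the same orthogonality relation. Every lattice congruence of a MOL respects $'$, so a simple MOL is simple as a lattice [Kal83].

An identity $s_1=s_2$ is equivalent to $(s_1\vee s_2)\wedge(s_1\wedge s_2)'=0$. We therefore ask only whether a term is **non-zero** in a given MOL, meaning that it takes a non-zero value there.

## 1.2 Regular rings

Rings have a unit. A ring $R$ is **regular** if for each $a$ there is $b$ with $aba=a$. Its principal right ideals then form a complemented modular lattice $L(R)$, with sum as join. This lattice is simple exactly when $R$ is.

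A **∗-regular ring** is a regular ring with an involution such that $a^*a=0$ implies $a=0$. In this case $L(R)$ is a MOL, with $aR\perp bR$ exactly when $a^*b=0$. Each element of $L(R)$ is generated by a unique projection $p=p^*=p^2$, with which we identify it, and $\varphi_p(aR)=paR$.

With the Moore–Penrose inverse $a^\dagger$ as an operation, ∗-regular rings form a variety. The centre of a subdirectly irreducible member is a field. Hence every ∗-regular ring is a subdirect product of ∗-regular algebras over prime fields.

An **anisotropic space** is a finite-dimensional right vector space $V$ over a division ring with involution, carrying a hermitian form such that $\langle v,v\rangle\ne0$ for $v\neq0$. Its subspaces form a MOL $L(V)$ of height $\dim V$. The ring $\operatorname{End}V$ is a simple Artinian ∗-regular ring, and $L(\operatorname{End}V)\cong L(V)$.

A lattice has **order** $n$ if $1$ is the join of $n$ independent, pairwise perspective elements. We use two coordinatization theorems.

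- **(J)** A simple complemented modular lattice of height at least $4$ is isomorphic to $L(R)$ for a regular ring $R$. This is a case of Jónsson's theorem on large partial frames [Jón60].
- **(N)** A MOL of order $n\ge4$ is isomorphic, as an ortholattice, to $L(S)$ for a ∗-regular ring $S$ [vN60, Part II].

## 1.3 The free field

Let $k$ be a field and $E$ a finite-dimensional $k$-space. The tensor algebra of $E$ is a free algebra. Its universal field of fractions $D$ is the **free field** on $E$. A matrix is **linear** if its entries lie in $k\oplus E\subseteq D$. The following facts are due to Cohn [Coh95, §4.5 and §6.3]; see also [CR99, FR04].

- **(F1)** Each element of $D$ has the form $cM^{-1}b$, where $M$ is a linear matrix invertible over $D$, and the row $c$ and column $b$ are over $k$.
- **(F2)** If a linear $n\times n$ matrix $M$ is not invertible over $D$, there are subspaces $X,Y\subseteq k^n$ with $X^TMY=0$ and $\dim X+\dim Y>n$.
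- **(F3)** A $k$-linear map $*:E\to E$ with $**=\mathrm{id}$ extends to an involution of $D$ fixing $k$. This follows from the universal property of $D$.

# 2. Terms as Protocols

We first replace a non-zero value of a term by a finite family of elements. In Section 2.2 that family is moved into a lattice which has coordinates.

## 2.1 Processes

By the De Morgan laws we may assume that terms are built from literals $x$ and $x'$ by $\wedge$ and $\vee$. We view a term as a tree, and write $\nu1,\nu2$ for the children of a node $\nu$. Two leaves are **opposite** if they are labelled $x$ and $x'$ for the same variable $x$.

**Definition 2.1.** A **process** for $t$ in a MOL $L$ assigns an element $v_\nu\in L$ to each node, so that:

- the element at the root is non-zero;
- $v_\nu\le v_{\nu1}\wedge v_{\nu2}$ at a meet node, and $v_\nu\le v_{\nu1}\vee v_{\nu2}$ at a join node;
- $v_\nu\perp v_\mu$ for opposite leaves $\nu,\mu$.

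**Lemma 2.2.** *A term $t$ is non-zero in $L$ if and only if it has a process in $L$.*

*Proof.* If $t$ takes a non-zero value, the values of its subterms form a process. Conversely, given a process, assign to $x$ the join of the $v_\nu$ over the leaves labelled $x$. Then $v_\mu\le x'$ at each leaf labelled $x'$. By induction, each $v_\nu$ lies below the value of the subterm at $\nu$. ∎

Call a process **tight** if $v_{\nu1}=v_{\nu2}=v_\nu$ at meet nodes, while at join nodes
$$v_{\nu1}\wedge v_{\nu2}=0,\qquad v_{\nu1}\vee v_{\nu2}=v_\nu\vee v_{\nu1}=v_\nu\vee v_{\nu2}.$$

**Lemma 2.3.** *Given a process and a non-zero $u$ below its root, there is a tight process with root $u$.*

*Proof.* We shrink the elements, working from the root to the leaves. Meet nodes are immediate. At a join node we have $u\le s_1\vee s_2$, where $u$ has already been shrunk. Replacing $s_2$ by $s_2\wedge(s_1\wedge s_2)'$, we may assume $s_1\wedge s_2=0$. Put
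$$u_1=s_1\wedge(u\vee s_2),\qquad u_2=s_2\wedge(u\vee s_1).$$
By modularity, each of $u_1\vee u_2$, $u\vee u_1$ and $u\vee u_2$ equals $(u\vee s_1)\wedge(u\vee s_2)$. Shrinking preserves the orthogonality of leaves. ∎

## 2.2 From lattices to rings

Our aim here is the following reduction.

**Proposition 2.4.** *If $t$ is non-zero in some MOL, then it is non-zero in a MOL of height at most $3$, or in $L(S)$ for some ∗-regular ring $S$.*

We prove it in two steps.

**Lemma 2.5.** *If $t$ is non-zero in some MOL, it is non-zero in a simple one.*

*Proof.* Take a tight process, and let $w$ be the join of its elements. It is a process in $[0,w]$. Suppose a homomorphism defined on $[0,w]$ sends $v_\nu$ to $0$. By tightness it sends $v_{\nu1}$ and $v_{\nu2}$ to $0$: at a join node their images are equal and have meet $0$. So a homomorphism that kills the root kills $w$. The process therefore survives in the quotient of $[0,w]$ by any maximal proper congruence. ∎

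**Lemma 2.6.** *If $t$ is non-zero in a simple MOL $L$ of height at least $4$, it is non-zero in a section of $L$ of order at least $4$.*

*Proof.* By (J), the underlying lattice is $L(R)$ for a simple regular ring $R$. Take a process $(v_\nu)$. Working down from the root, choose $y_\nu\in v_\nu$, non-zero at the root, such that
$$y_\nu=y_{\nu1}=y_{\nu2}\ \text{ at meet nodes},\qquad y_\nu=y_{\nu1}+y_{\nu2}\ \text{ at join nodes}.\tag{1}$$
List these elements as $y_1,\dots,y_n$, with $y_1$ at the root.

To *shrink* a non-zero $r\in R$ will mean to replace it by a non-zero element of $rR$. If $ar\neq0$, we can shrink $r$ so that left multiplication by $a$ is injective on $rR$. Indeed, choose $b$ with $(ar)b(ar)=ar$ and replace $r$ by $rbar$.

Start with $r\ne0$ such that $y_1$ is injective on $rR$. Choose independent non-zero right ideals $e_1R,\dots,e_4R$. For $i=1,\dots,4$ in turn, use the simplicity of $R$ to find $s_i$ with $e_is_iy_1r\ne0$. Put $y_{n+i}=e_is_iy_1$, and shrink $r$ so that $y_{n+i}$ is injective on $rR$.

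Call $J\subseteq\{1,\dots,n+4\}$ *free at* $r$ if the map
$$(rR)^J\to R,\qquad (z_j)\mapsto\sum_{j\in J}y_jz_j$$
is injective. The last four indices are free at $r$, and freeness persists under shrinking. Shrink $r$ and choose $J$ free at $r$ so that $|J|$ is as large as possible. Then $|J|\ge4$. Put
$$u=\bigoplus_{j\in J}y_jrR .$$
The summands are independent and isomorphic, hence pairwise perspective. Thus $[0,u]$ has order $|J|$.

Keep $u$ fixed. For any index $j$ and any non-zero $r'\in rR$, some non-zero $r''\in r'R$ satisfies $y_jr''\in u$. Otherwise $j\notin J$ and $J\cup\{j\}$ would be free at $r'$, contrary to maximality. Applying this to each $j$ in turn gives a non-zero $r''\in rR$ with $y_jr''\in u$ for all $j$.

The elements $y_\nu r''R\le v_\nu$ now form a process in $[0,u]$. The conditions at inner nodes follow from (1), and the root is non-zero because $y_1$ is injective on $rR$. ∎

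Proposition 2.4 follows from these two lemmas and (N).

# 3. Softness of the Free Field

A process in a ring has inner products which satisfy certain linear relations. We want a finite-dimensional space whose inner products satisfy the same relations. The natural candidate treats the inner products as free variables, subject to those relations only. The difficulty is that the new scalars might create isotropic vectors. In this section we show that they do not: an isotropic vector over the free field always has a reason over the ground field. This is the form that softness takes in our setting.

**Definition 3.1.** A **formal space** over $k$ consists of finite-dimensional $k$-spaces $U$ and $E$, a linear map $*:E\to E$ with $**=\mathrm{id}$, and a bilinear map $\langle\ ,\ \rangle:U\times U\to E$ such that
$$\langle w,u\rangle=\langle u,w\rangle^*,\qquad \langle u,u\rangle\ne0\ \text{ for }u\ne0 .$$

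Let $D$ be the free field on $E$, with the involution given by (F3). The **free extension** of $U$ is $U\otimes_kD$, with the hermitian form $\langle u\otimes d,\,w\otimes e\rangle=d^*\langle u,w\rangle e$.

**Theorem 3.2 (Softness).** *The free extension of a formal space is an anisotropic space.*

*Proof.* Identify $U$ with $k^n$, and let $H$ be the Gram matrix, whose entries lie in $E$. For matrices over $D$, the star denotes the conjugate transpose. Suppose that $y\in D^n$ is non-zero and $y^*Hy=0$.

*Step 1: a minimal description of $y$.* Consider triples $(P,z,c)$, where $P$ is a linear $m\times(m+1)$ matrix of rank $m$ over $D$, $z\in D^{m+1}$, and $c$ is an $n\times(m+1)$ matrix over $k$, such that
$$Pz=0,\qquad y=cz .$$
Such triples exist. Applying (F1) to each coordinate and taking a block sum gives $y=c_0M^{-1}b$. We then take $P=(-b\mid M)$, $z=(1,M^{-1}b)$ and $c=(0\mid c_0)$. Fix a triple with $m$ least.

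We claim that, for subspaces $T\subseteq k^m$ and $S\subseteq k^{m+1}$,
$$T^TPS=0\ \text{ and }\ T\ne0\quad\Longrightarrow\quad\dim T+\dim S\le m.\tag{2}$$
Suppose not, and let $r=\dim T$. After changes of basis over $k$,
$$P=\begin{pmatrix}P_{11}&0\\P_{21}&P_{22}\end{pmatrix}$$
with $P_{11}$ of size $r\times r$. The rows of $P$ are independent, so $P_{11}$ is invertible and $P_{22}$ has rank $m-r$. Hence the first $r$ coordinates of $z$ vanish, and $P_{22}$ yields a smaller triple. This proves (2).

*Step 2: a singular linear matrix.* Put $B=c^THc$, so that $B=B^*$ and $z^*Bz=0$. The columns of $P^*$ span an $m$-dimensional subspace of the kernel of the non-zero functional $z^*$, and hence span that kernel. So $Bz=-P^*\zeta$ for some $\zeta\in D^m$. The linear matrix
$$\mathcal B=\begin{pmatrix}B&P^*\\P&0\end{pmatrix},$$
of size $2m+1$, therefore annihilates $(z,\zeta)$. By (F2) there are $X,Y\subseteq k^{m+1}\oplus k^m$ with
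$$X^T\mathcal BY=0,\qquad \dim X+\dim Y\ge2m+2 .$$

*Step 3: $X$ and $Y$ are graphs.* Let $X_1$ be the projection of $X$ to $k^{m+1}$, and put $X_0=\{\lambda:(0,\lambda)\in X\}$. Define $Y_1,Y_0$ in the same way. From $X^T\mathcal BY=0$ we get $X_0^TPY_1=0$ and $X_1^TP^*Y_0=0$. The second equation gives $Y_0^TPX_1=0$. Also
$$(\dim X_0+\dim Y_1)+(\dim Y_0+\dim X_1)\ge2m+2 .$$
By (2), each bracket is at most $m+1$, with equality only if its first term is $0$. Hence $X_0=Y_0=0$ and $X_1=Y_1=k^{m+1}$.

Thus $X$ and $Y$ are the graphs of $-\Lambda$ and $-\Lambda'$ for some $m\times(m+1)$ matrices $\Lambda,\Lambda'$ over $k$. The equation $X^T\mathcal BY=0$ becomes
$$B=\Lambda^TP+P^*\Lambda'.$$

*Step 4: the matrices $\Lambda$ and $\Lambda'$ vanish.* The image and kernel of an $m\times(m+1)$ matrix $\Theta$ over $k$ have dimensions adding up to $m+1$. So (2) gives:
$$\text{if }\ \Theta^TPw=0\ \text{ for all }w\in\ker\Theta,\ \text{ then }\ \Theta=0.\tag{3}$$
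Since $B=B^*$, the difference $\Theta=\Lambda-\Lambda'$ satisfies $\Theta^TP=P^*\Theta$. By (3), $\Lambda=\Lambda'$.

Now let $w\in\ker\Lambda\subseteq k^{m+1}$. Then $\langle cw,cw\rangle=w^TBw=0$. As $U$ is a formal space, $cw=0$. Hence
$$\Lambda^TPw=Bw=c^THcw=0 .$$
By (3) again, $\Lambda=0$. We have just seen that $c$ vanishes on $\ker\Lambda$, so $c=0$ and $y=0$. This is a contradiction. ∎

**Remark 3.3.** For two quadratic forms and commuting variables, the corresponding statement is the Amer–Brumer theorem [Bru78]. It fails for three forms. The conics through three conjugate, non-collinear points defined over a cubic field have no common rational point. Yet the generic such conic has a point over its field of definition, by Springer's theorem on extensions of odd degree. It is therefore essential that the variables do not commute.

Formal spaces are easy to enlarge, as we record for later use.

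**Lemma 3.4.** *Let $U$ be a formal space. Adjoin new basis vectors $f_1,\dots,f_r$ to $U$, and new self-adjoint basis vectors $s_1,\dots,s_r$ to $E$. Put $\langle f_i,f_i\rangle=s_i$ and $\langle U,f_i\rangle=0$. Choose the $\langle f_i,f_j\rangle$ for $i\neq j$ in the original space $E$, subject only to hermitian symmetry. The result is a formal space.*

*Proof.* The coefficient of $s_i$ in $\langle u,u\rangle$ is the square of the $f_i$-coordinate of $u$. So an isotropic vector lies in the original space $U$, and is zero. ∎

# 4. The Whitman Theorem

We now determine which sets of constraints on inner products can be met. Section 4.2 applies the answer to lattice terms, and Section 4.3 treats ring terms.

## 4.1 Systems and their closures

**Definition 4.1.** A **system** $\Sigma$ consists of unknowns $y_1,\dots,y_n$ and a finite set $\mathcal C$ of integer $n\times n$ matrices. A **solution** is a list of vectors satisfying
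$$\sum_{j,l}C_{jl}\langle y_j,y_l\rangle=0\qquad(C\in\mathcal C).$$
The vectors may lie in a formal space, in an anisotropic space, or in a ∗-regular ring with $\langle a,b\rangle=a^*b$. The solution is **non-trivial** if $y_1\ne0$.

For columns $a,b$, the matrix $ab^T$ says that $\sum a_jy_j\perp\sum b_jy_j$. In particular, $aa^T$ says that $\sum a_jy_j=0$.

As with the proto-processes of [Pas04], we close the given data under the rules that every model obeys.

**Definition 4.2.** Let $k$ be a prime field. A subspace $\Omega\subseteq M_n(k)$ is **closed** if:

- $C\in\Omega$ implies $C^T\in\Omega$;
- $aa^T\in\Omega$ implies $ab^T\in\Omega$ for all $b\in k^n$.

The system **collapses over** $k$ if the least closed subspace containing the image of $\mathcal C$ contains $e_1e_1^T$.

**Proposition 4.3.** *For a system $\Sigma$ the following are equivalent:*

1. *$\Sigma$ has a non-trivial solution in a ∗-regular ring.*
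2. *There is a prime field over which $\Sigma$ does not collapse.*
3. *$\Sigma$ has a non-trivial solution in a formal space.*
4. *$\Sigma$ has a non-trivial solution in an anisotropic space.*

We call such a system **consistent**.

*Proof.* (1)⇒(2). Pass to a quotient which is an algebra over a prime field $k$ and in which $y_1\neq0$. The matrices over $k$ that the solution satisfies form a closed subspace. This subspace contains $\mathcal C$ and omits $e_1e_1^T$.

(2)⇒(3). Let $\Omega$ be the least closed subspace containing $\mathcal C$. The set
$$Z=\{a:aa^T\in\Omega\}=\{a:ab^T\in\Omega\text{ for all }b\}$$
is a subspace of $k^n$ that omits $e_1$. Put $U=k^n/Z$ and $E=M_n(k)/\Omega$, with $*$ induced by transposition. Let $\langle a,b\rangle$ be the class of $ab^T$. This is a formal space, and the classes of $e_1,\dots,e_n$ form a non-trivial solution.

(3)⇒(4). Apply Theorem 3.2.

(4)⇒(1). Define $Y_j\in\operatorname{End}V$ by $Y_jv=y_j\langle y_1,v\rangle$. Then $Y_j^*Y_lv=y_1\langle y_j,y_l\rangle\langle y_1,v\rangle$, so the $Y_j$ form a non-trivial solution. ∎

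## 4.2 Modular ortholattices

For a term $t$, let $\Sigma_t$ have one unknown $y_\nu$ for each node, the root coming first. Its constraints are the linear relations (1), together with $y_\nu\perp y_\mu$ for opposite leaves.

**Theorem 4.4 (Whitman theorem).** *Let $t$ be a term with $j$ join nodes. The following are equivalent:*

1. *$t$ is non-zero in some MOL.*
2. *$t$ is non-zero in a MOL of height at most $3$, or $\Sigma_t$ is consistent.*
3. *$t$ is non-zero in a MOL of height at most $\max(3,j+1)$.*

*Proof.* (1)⇒(2). By Proposition 2.4 we may suppose that $t$ has a process $(v_\nu)$ in $L(S)$, with $S$ ∗-regular. Choose $y_\nu\in v_\nu$ satisfying the linear relations, as in the proof of Lemma 2.6. These elements form a non-trivial solution of $\Sigma_t$.

(2)⇒(3). If $\Sigma_t$ is consistent, take a non-trivial solution in an anisotropic space, and let $V$ be its span. The root and the left children of the join nodes span $V$, so $\dim V\le j+1$. The subspaces spanned by the individual $y_\nu$ form a process in $L(V)$.

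(3)⇒(1) is immediate. ∎

This establishes Theorem A, with an explicit bound on the height of a counterexample.

## 4.3 ∗-regular rings

The same method proves Theorem B. For the relation of this theorem to linear representations of ∗-regular rings, see [HS16].

*Proof of Theorem B.* Suppose a term $\tau$ takes a non-zero value $\tau(\bar a)$ in a ∗-regular ring $R$. We may assume that $R$ is an algebra over a prime field $k$.

Since $(a^\dagger)^*=(a^*)^\dagger$, we may also assume that $*$ is applied only to variables. For a term $\rho$ of this form, let $\rho^*$ denote the term of this form that represents its adjoint. The two have the same size if stars are not counted.

To *run* a term $\sigma$ on $y\in R$, record $y$ and $\sigma(\bar a)y$, and then continue as follows.

- If $\sigma$ is a constant, a variable or a starred variable, stop.
- If $\sigma=\rho_1\pm\rho_2$, run $\rho_1$ and $\rho_2$ on $y$.
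- If $\sigma=\rho_1\rho_2$, run $\rho_2$ on $y$, and run $\rho_1$ on $\rho_2(\bar a)y$.
- If $\sigma=\rho^\dagger$, put $w=\sigma(\bar a)y$ and $\kappa=y-\rho(\bar a)w$, and choose $z$ with $w=\rho(\bar a)^*z$. Note that $\rho(\bar a)^*\kappa=0$. Run $\rho$ on $w$, and run $\rho^*$ on $z$ and on $\kappa$.

Running $\tau$ on $1$ records finitely many elements. Let $U$ be their $k$-span, and let $E$ be the $k$-span of the products $u^*w$ for $u,w\in U$. This is a formal space. By Theorem 3.2 its free extension $V=U\otimes D$ is anisotropic.

Let $x$ be a variable with value $a$. Let $V_1$ and $V_2$ be the $D$-spans of the elements on which $x$ and $x^*$, respectively, were run. Left multiplication by $a$ and by $a^*$ is $k$-linear on the corresponding $k$-spans. It therefore extends to $D$-linear maps $\alpha:V_1\to V$ and $\beta:V_2\to V$. We have $\langle w,\alpha u\rangle=\langle\beta w,u\rangle$ for $u\in V_1$ and $w\in V_2$, because this holds on the spanning elements.

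Define $X\in\operatorname{End}V$ to be $\alpha$ on $V_1$, and the adjoint $\beta^*:V\to V_2$ on $V_1^\perp$. Then $\langle w,Xv\rangle=\langle\beta w,v\rangle$ for all $w\in V_2$ and $v\in V$. So $X^*$ agrees with $\beta$ on $V_2$.

Assign $X$ to $x$, for each variable. By induction on size, $\sigma(\bar X)y=\sigma(\bar a)y$ whenever $\sigma$ was run on $y$. Only the case $\sigma=\rho^\dagger$ needs comment. There the induction hypothesis gives
$$w\in\operatorname{im}\rho(\bar X)^*,\qquad y-\rho(\bar X)w\in\ker\rho(\bar X)^*,$$
and these two conditions characterize $\rho(\bar X)^\dagger y$.

Hence $\tau(\bar X)$ sends the vector $1\in U$ to the non-zero vector $\tau(\bar a)$. So $\tau$ is non-zero in $\operatorname{End}V$. ∎

# 5. Deciding Identities

This section proves Theorem C. We first show that every system is expressed by a term, and then that systems express Diophantine equations. The reduction in the other direction comes last.

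## 5.1 From systems to terms

**Proposition 5.1.** *From a system $\Sigma$ one can compute a term $t_\Sigma$ which is non-zero in some MOL if and only if $\Sigma$ is consistent.*

We begin by simplifying the constraints.

**Lemma 5.2.** *From $\Sigma$ one can compute a system, consistent if and only if $\Sigma$ is, in which every constraint says that two integer combinations of the unknowns are orthogonal.*

*Proof.* Write a constraint as $\sum_l\langle\alpha_l,\beta_l\rangle=0$, where $\alpha_l=y_l$ and $\beta_l=\sum_jC_{lj}y_j$. Introduce new unknowns $\hat\alpha_l,\hat\beta_l$, and replace the constraint by
$$\alpha_l\perp\hat\beta_l,\qquad \hat\alpha_l\perp\beta_l,\qquad \alpha_l+\hat\alpha_l\perp\beta_l+\hat\beta_l,$$
$$\hat\alpha_l\perp\hat\beta_{l'}\ \ (l\ne l'),\qquad \sum_l\hat\alpha_l\perp\sum_l\hat\beta_l .$$
The first line gives $\langle\hat\alpha_l,\hat\beta_l\rangle=-\langle\alpha_l,\beta_l\rangle$. The second line then gives the original constraint.

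Conversely, given a solution in a formal space, adjoin the new vectors by Lemma 3.4. Put $\langle\hat\alpha_l,\hat\beta_l\rangle=-\langle\alpha_l,\beta_l\rangle$, and make all other pairs of distinct new vectors orthogonal. ∎

*Proof of Proposition 5.1.* Assume that $\Sigma$ has the form given by Lemma 5.2. Let $\mu\ge4$ bound the absolute values of the coefficients in its combinations. Form a list $w_1,\dots,w_M$ containing:

- $\mu$ copies of each unknown and $\mu$ copies of its negative, with $w_1,\dots,w_4$ being copies of $y_1$;
- each combination that occurs in a constraint.

Let $\mathcal G$ be the set of pairs $(i,j)$ corresponding to the constraints $w_i\perp w_j$. Let $\mathcal I$ be the set of non-empty $I\subseteq\{1,\dots,M\}$ for which $\sum_{i\in I}w_i$ is formally zero.

Suppose elements $\omega_1,\dots,\omega_M$ of an abelian group satisfy $\sum_{i\in I}\omega_i=0$ for all $I\in\mathcal I$. Then they are the values of the $w_i$ under one assignment to the unknowns. Indeed, the two-element sets in $\mathcal I$ make all copies agree, and every other $w_i$ is cancelled by a suitable set of copies.

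We give each $w_i$ a channel $p_i$ of its own, and read all channels through a common element $q$. Take variables $x_1,\dots,x_M$, $q$, and $z_{ij}$ for $(i,j)\in\mathcal G$. Define
$$p_i=x_i\wedge\bigwedge_{j\ne i}x_j',\qquad p_I=\bigvee_{i\in I}p_i,$$
$$v=\bigwedge_{I\in\mathcal I}\big(\varphi_{p_I}(q)\big)'\ \wedge\bigwedge_{(i,j)\in\mathcal G}\Big(\big(\varphi_{p_i}\varphi_q(z_{ij})\big)'\wedge\big(\varphi_{p_j}\varphi_q(z_{ij}')\big)'\Big),$$
$$t_\Sigma=\bigwedge_{i=1}^4\varphi_q\varphi_{p_i}(v).$$
The $p_i$ are pairwise orthogonal under every assignment. In $L(S)$, and likewise in $L(V)$, an element $r$ lies in $v$ exactly when
$$q\sum_{i\in I}p_ir=0\quad(I\in\mathcal I),\qquad z_{ij}\,qp_ir=0=(1-z_{ij})\,qp_jr\quad((i,j)\in\mathcal G).\tag{4}$$

Suppose that $t_\Sigma$ is non-zero in some MOL. Wherever $t_\Sigma\ne0$, the orthogonal elements $p_1,\dots,p_4$ are non-zero, so the height is at least $4$. By Proposition 2.4, $t_\Sigma$ is therefore non-zero in some $L(S)$. Choose $r\in v$ with $qp_1r\ne0$, and put $\omega_i=qp_ir$. By (4), the $\omega_i$ have sum zero on each $I\in\mathcal I$, and $\omega_i^*\omega_j=0$ for $(i,j)\in\mathcal G$. They give a non-trivial solution of $\Sigma$.

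Conversely, take a non-trivial solution in a formal space $U$, and regard the $w_i$ as vectors of $U$. By Lemma 3.4, adjoin $f_1,\dots,f_M$ with $\langle f_i,f_j\rangle=-\langle w_i,w_j\rangle$ for $i\ne j$. Let $V$ be the free extension of the enlarged space, with scalars $D$. The vectors $w_i+f_i$ are pairwise orthogonal. Assign
$$x_i=(w_i+f_i)D,\qquad q=U\otimes D,\qquad z_{ij}=w_jD,$$
and put $r=\sum_i(w_i+f_i)$. Then $p_i=x_i$ and $qp_ir=w_i$, so (4) holds. Hence the value of $t_\Sigma$ contains $w_1=\dots=w_4\ne0$. ∎

## 5.2 From equations to systems

**Proposition 5.3.** *From an integer polynomial $f$ one can compute a system which is consistent if and only if $f$ has no rational zero.*

*Proof.* Using extra variables, replace $f=0$ by equations of degree at most two in $\xi_1,\dots,\xi_n$. Make them homogeneous quadratic with a new variable $\xi_0$, and add
$$\eta_1^2-2\eta_2^2=\xi_0^2,\qquad \eta_1^2=\xi_1^2+\dots+\xi_n^2+\theta_1^2+\dots+\theta_4^2 .$$
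If $\xi_0=0$ in a rational solution, then $\eta_1=\eta_2=0$, and so every variable vanishes. On the other hand, any rational solution of the original equations extends to a solution with $\xi_0=1$. This is because Pell's equation has arbitrarily large solutions and every non-negative rational is a sum of four squares.

We thus obtain symmetric integer $N\times N$ matrices $A_1,\dots,A_d$ such that $f$ has a rational zero if and only if some non-zero $m\in\mathbb Q^N$ satisfies $m^TA_im=0$ for all $i$.

Compute a $\mathbb Z$-basis of the group
$$\Gamma=\Big\{C\in M_N(\mathbb Z):\sum_{j,l}C_{jl}(A_i)_{jl}=0\text{ for all }i\Big\}.$$
The system has unknowns $y,b_1,\dots,b_N,c_1,\dots,c_N$, with $y$ first. Its constraints are
$$\sum_{j,l}C_{jl}\langle b_j,b_l\rangle=0\quad(C\text{ in the basis}),\qquad \langle c_j,b_l\rangle=\delta_{jl}\langle y,y\rangle .$$

Suppose $m$ exists. We may take its entries to be coprime integers, and then $mm^T\in\Gamma$. In any solution, $b=\sum m_jb_j$ satisfies $\langle b,b\rangle=0$, so $b=0$. Hence $m_j\langle y,y\rangle=\langle c_j,b\rangle=0$ for all $j$, and $y=0$. The system is inconsistent.

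Suppose no such $m$ exists. Let $U$ be the $\mathbb Q$-space with the unknowns as a basis. Let $E$ have basis $t_1,\dots,t_d,s_0,\dots,s_N$, with $*$ the identity. Define a symmetric bilinear map by
$$\langle b_j,b_l\rangle=\sum_i(A_i)_{jl}\,t_i,\quad \langle y,y\rangle=s_0,\quad \langle c_j,c_j\rangle=s_j,\quad \langle c_j,b_l\rangle=\delta_{jl}s_0,$$
with all other products of basis vectors zero. The constraints hold.

Let $\alpha y+\sum m_jb_j+\sum\gamma_jc_j$ be isotropic. The coefficients of $s_1,\dots,s_N$ give $\gamma_j=0$ for all $j$. The coefficient of $s_0$ then gives $\alpha=0$, and those of the $t_i$ give $m=0$. So $U$ is a formal space, and the system is consistent. ∎

Together, Propositions 5.1 and 5.3 compute from $f$ a term $t$ such that $t=0$ holds in all MOLs exactly when $f$ has a rational zero.

## 5.3 From terms to equations

**Lemma 5.4.** *From a system $\Sigma$ one can compute finitely many integer polynomial equations which, for each prime field $k$, are solvable in $k$ if and only if $\Sigma$ collapses over $k$.*

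*Proof.* For $a_1,\dots,a_i\in k^n$, let $\Omega(a_1,\dots,a_i)$ be the span of $\mathcal C$, its transposes, and all $a_jb^T$ and $ba_j^T$ with $j\le i$ and $b\in k^n$. We claim that $\Sigma$ collapses over $k$ exactly when there are $a_1,\dots,a_{n+1}$ with
$$a_{n+1}=e_1,\qquad a_ia_i^T\in\Omega(a_1,\dots,a_{i-1})\quad(1\le i\le n+1).$$

Given such a sequence, induction shows that each $\Omega(a_1,\dots,a_i)$ lies in every closed subspace containing $\mathcal C$. So $\Sigma$ collapses.

Conversely, keep choosing $a_i$ outside the span of the earlier vectors with $a_ia_i^T\in\Omega(a_1,\dots,a_{i-1})$, for as long as possible. This stops after at most $n$ steps, and the subspace reached is closed. If $\Sigma$ collapses, that subspace contains $e_1e_1^T$. Pad the sequence with zeros and end it with $e_1$.

Finally, membership in each span is expressed by polynomial equations, with the coefficients as extra unknowns. These equations do not depend on $k$. ∎

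By Theorem 4.4 and Proposition 4.3, the identity $t=0$ holds in all MOLs if and only if:

1. it holds in all MOLs of height at most $3$;
2. the equations attached to $\Sigma_t$ are solvable modulo every prime; and
3. those equations are solvable in $\mathbb Q$.

Condition 1 is decidable by Proposition A.1. Condition 2 is decidable by Ax's theorem [Ax67], which gives an algorithm for deciding whether a finite system of integer polynomial equations is solvable modulo every prime.

If either test fails, output the constant polynomial $1$. Otherwise output the sum of the squares of the polynomials defining the equations. The output has a rational zero exactly when $t=0$ holds in all MOLs. Theorem C is now proved.

**Corollary 5.5.** *The word problem for the free modular ortholattice on countably many generators is solvable if and only if Hilbert's tenth problem over $\mathbb Q$ is. In particular, the main theorem of [Ope26] implies that it is unsolvable.*

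# 6. Conclusion and Further Directions

We read lattice terms as protocols, and reduced their processes to systems of linear constraints on inner products. Softness of the free field showed that a system can fail only by collapsing over the prime fields. This gave a Whitman theorem, from which generation by lattices of finite height follows. Collapse over $\mathbb Q$ is a Diophantine condition of full generality, and this determined the degree of the word problem.

**Further directions.** Our construction changes the scalars, so it need not stay inside a given subvariety. It therefore does not decide whether every variety of modular ortholattices is generated by its members of finite height. Also, the number of variables in $t_\Sigma$ grows with $\Sigma$. We have not determined whether a fixed number of generators suffices in Theorem C.

# Appendix A. Lattices of Height Three

Projective planes need not have coordinates, so they are treated separately. The argument is the classical free completion of a partial plane, applied to polarities.

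**Proposition A.1.** *It is decidable whether a term $t$ is non-zero in some MOL of height at most $3$.*

*Proof.* Taking a product with a finite Boolean algebra, we may restrict attention to height exactly $3$. The atoms of such a MOL form a loopless graph under $\perp$. Any two distinct atoms $a,b$ have exactly one common neighbour, namely $(a\vee b)'$.

Conversely, consider a loopless graph with at least two vertices, in which any two distinct vertices have exactly one common neighbour. Take the vertices as points and their neighbourhoods as lines. Each line has at least two points, two points lie on one line, and two lines meet in one point. Adding $0$ and $1$ gives a MOL of height $3$, in which the orthocomplement of a point is its neighbourhood.

A **pattern** for $t$ is a finite loopless graph without $4$-cycles, together with a label $g_\nu$ for each node of $t$. Each label is a vertex or $0$, and we require:

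- the label of the root is a vertex;
- $g_\nu=g_{\nu1}=g_{\nu2}$ at meet nodes;
- at a join node, either $g_\nu\in\{0,g_{\nu1},g_{\nu2}\}$, or the three labels are distinct vertices with a common neighbour;
- the labels of opposite leaves are adjacent whenever both are vertices.

Suppose $t$ is non-zero in a MOL of height $3$. By Lemma 2.3 it has a tight process whose root is an atom. By tightness and modularity, all its elements are atoms or $0$. These atoms, together with one common neighbour for each join node that needs it, form a pattern. The number of vertices is at most twice the number of nodes of $t$.

Conversely, take a pattern, adding an isolated vertex if it has only one. Whenever two vertices have no common neighbour, add a new vertex adjacent to just those two. This creates no $4$-cycle. Repeat, arranging that every pair is eventually treated. In the union, any two vertices have exactly one common neighbour. The labels form a process for $t$ in the resulting MOL.

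It therefore suffices to search the finitely many patterns within the stated bound. ∎
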